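\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,fullpage,enumerate,hyperref}
\newtheorem{theointro}{Theorem}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{subsection}
\newenvironment{pf}{\noindent\underline{Proof}: }{$\blacksquare$\medskip}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\bG{\mathbf{G}}
\def\cV{\mathcal{V}}
\def\cN{\mathcal{N}}
\def\vt{\vartheta}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fk{\mathfrak{k}}
\def\fp{\mathfrak{p}}
\def\fs{\mathfrak{s}}
\def\ft{\mathfrak{t}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}

\title{Archimedean Galois periods: Prasad's conjecture and the twisted Gan-Gross-Prasad conjecture over $\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

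\begin{document}
\maketitle

\begin{abstract}
We prove Prasad's conjecture on Galois periods for the extension $\C/\R$ and every quasi-split real reductive group $\bG$. The multiplicities of a generic irreducible representation of $\bG(\C)$, taken over the pure inner forms of $\bG$, add up to the length of the fiber of base change from the opposite group. We actually compute the multiplicity for each real form separately and for every standard module, with no regularity or unitarity assumption. We also prove the twisted Gan-Gross-Prasad conjecture for the restriction from $\GL_n(\C)$ to unitary groups. The proofs are purely local.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines the dimension of the space of $\bG(\R)$-invariant linear forms on any generic irreducible representation of $\bG(\C)$, for any connected reductive group $\bG$ over $\R$. The answer confirms a conjecture of Prasad for the extension $\C/\R$. The same method settles the twisted Gan-Gross-Prasad conjecture for this extension.

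Let $E/F$ be a quadratic extension of local fields. Flicker's Zeta integrals for the Asai $L$-function are periods over $\GL_n(F)$ of Whittaker functions on $\GL_n(E)$. Their Archimedean theory is due to Beuzart-Plessis \cite{BP1}. It was recently completed by Jo and Yadav \cite{JY}, and Yadav \cite{Ya} has related their exceptional poles to invariant linear forms. Beuzart-Plessis developed this theory in order to show that $L^2(\GL_n(F)\backslash \GL_n(E))$ is governed by base change from a unitary group \cite{BP2}. Prasad \cite{Pr} predicts that base change governs the periods over $\bG(F)$ for every reductive group $\bG$, and for each generic representation of $\bG(E)$ rather than for almost all of them.

We recall his prediction for $\C/\R$. Let $\bG$ be quasi-split and set $G=\bG(\C)$. A class $x\in H^1(\R,\bG)$ defines a pure inner form, whose group of real points is a subgroup $H_x$ of $G$. Each $H_x$ has a canonical quadratic character $\omega$ (see Section \ref{S:statement}). The {\em opposite group} $\bG^{op}$ is the quasi-split group obtained by twisting $\bG$ by the Chevalley involution. For instance, the opposite of $\GL_n$ is a unitary group.

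Let $\phi:\C^\times\to \widehat{G}$ be a Langlands parameter for $G$, with centralizer $S_\phi$. A {\em lift} of $\phi$ is a parameter $\widetilde\phi:W_\R\to {}^L\bG^{op}$ which restricts to $\phi$ on $\C^\times$. Lifts are taken up to conjugation by $S_\phi$. Near $\widetilde\phi$, the base change map between the varieties of parameters is the finite map $\fs_{\widetilde\phi}/\!/S_{\widetilde\phi}\to \fs_\phi/\!/S_\phi$. Its degree at $\widetilde\phi$ is
$$\deg(\widetilde\phi)=\dim\Big(\C[\fs_{\widetilde\phi}]^{S_{\widetilde\phi}}\big/\big(\C[\fs_\phi]_+^{S_\phi}\big)\Big).$$

Recall that every irreducible representation of $G$ is the Langlands quotient of a standard module, and that the generic ones are the irreducible standard modules.

\begin{theointro}\label{T1}
Let $\bG$ be a quasi-split connected reductive group over $\R$, and let $I$ be a standard module of $\bG(\C)$ with parameter $\phi$. Then:
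\begin{enumerate}[(i)]
\item We have
$$\sum_{x\in H^1(\R,\bG)}\dim\Hom_{H_x}(I,\omega)=\sum_{\widetilde\phi\ \mathrm{lift\ of}\ \phi}\deg(\widetilde\phi).$$
\item If $\phi$ has a lift, then $\Hom_{\bG(\R)}(I,\omega)\neq 0$.
\item Let $\pi$ be any irreducible representation of $\bG(\C)$. If $\Hom_H(\pi,\omega)\neq 0$ for the group of real points $H$ of some inner form of $\bG$, then the parameter of $\pi$ has a lift.
\end{enumerate}
\end{theointro}

Prasad's general formula has two further factors, which involve the component group of $S_\phi$. They equal $1$ here because $S_\phi$ is connected. So Theorem \ref{T1}, applied to irreducible $I$, is his conjecture for $\C/\R$.

We deduce it from a finer statement, Theorem \ref{T:main}. For any real form $H$ of $G$ and any character $\eta$ of $H/H^0$, that theorem expresses $\dim\Hom_H(I,\eta)$ as the number of $H$-orbits of an explicit type on the flag variety.

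Our second result concerns the twisted Gan-Gross-Prasad problem \cite{GGP}. It is the analog for unitary groups of the problem underlying Flicker's integrals, with the Schwartz space of $\R^n$ replaced by a Weil representation. Fix a nontrivial additive character of $\R$ and a unitary character $\kappa$ of $\C^\times$ extending the sign character of $\R^\times$. These give a smooth Weil representation $\Omega_V$ of $U(V)$ for every nondegenerate skew-Hermitian space $V$ over $\C$. Each character of $U(1)$ occurs in $\Omega_V$ for exactly one of the two skew-Hermitian lines $V$.

\begin{theointro}\label{T2}
Let $I=\chi_1\times\dots\times\chi_n$ be a standard module of $\GL_n(\C)$. Let $V_i$ be the line such that $\chi_{i}|_{U(1)}$ occurs in $\Omega_{V_i}$. Then, for every skew-Hermitian space $V$ of dimension $n$,
$$\dim\Hom_{U(V)}(I\widehat\otimes\overline{\Omega_V},\C)=\begin{cases}1&\text{if } V\simeq V_1\oplus\dots\oplus V_n,\\ 0&\text{otherwise.}\end{cases}$$
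In particular, for an irreducible representation the sum over $V$ of these multiplicities is at most $1$, and it equals $1$ if the representation is generic.
\end{theointro}

Let us say what was known. The Plancherel formula for $\bG(\R)\backslash \bG(\C)$ is due to Harinck \cite{Ha}. For parameters in general position, counting invariant forms by counting orbits is classical (see \cite{vdB}), and orbit calculations of this kind are part of the evidence for the conjecture. For $\GL_n(\R)$, a necessary condition for distinction was found by Kemarsky \cite{Ke}, and the distinguished generic representations were classified by Pattanayak, Wu and Zhang \cite{PWZ}. For unitary groups, Feigon, Lapid and Offen \cite{FLO} gave a lower bound for the multiplicity of generic representations, and Aizenbud and Lapid gave an upper bound in an appendix to that paper. The two bounds do not agree in general, and the exact value was obtained over $p$-adic fields by Beuzart-Plessis \cite{BP4}. He also proved part of Prasad's conjecture for square-integrable representations of $p$-adic groups \cite{BP3}. For the twisted Gan-Gross-Prasad conjecture over $p$-adic fields we refer to \cite{GGP} and \cite{CG}. To our knowledge, neither Theorem \ref{T1} nor Theorem \ref{T2} was known.

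The difficulty in Theorem \ref{T1} lies at singular parameters. For the representation induced from the trivial character, every orbit on the flag variety could a priori carry an invariant form. Yet the true multiplicity is only the number of open orbits. We prove this by bounding the associated graded of the Harish-Chandra module with the coinvariant algebra of a folded Weyl group. The same algebra, formed in the dual group, computes $\deg(\widetilde\phi)$.

Several ingredients are borrowed. The positivity argument which removes normal derivatives extends to all groups the one used by Aizenbud-Lapid and Kemarsky for $\GL_n$. Passing to the associated graded is the usual way to prove that multiplicities are finite; here it turns out to be sharp. Constructing forms from a closed orbit and an open orbit, and then moving them in a holomorphic family, is also standard.

Our results have two limits. We prove nothing over $p$-adic fields. For non-generic irreducible representations we obtain only necessary conditions and upper bounds.

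The paper is organized as follows. Part \ref{P:prelim} collects the tools. Sections \ref{S:groups} to \ref{S:forms} fix the notation for principal series and orbits. Sections \ref{S:bruhat} and \ref{S:families} recall how invariant forms are bounded and constructed, and Section \ref{S:invariants} contains the invariant theory. In Part \ref{P:main}, the multiplicity formula is stated in Section \ref{S:statement} and proved in Sections \ref{S:positivity} to \ref{S:lower}. Section \ref{S:fibers} computes the fibers of base change. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S:proof1} and \ref{S:proof2}.

\subsection{General notation}

Representations are smooth Fr\'echet representations of moderate growth, and $\Hom$ always means continuous maps. For a Lie group $J$, we write $J^0$ for its identity component, $\mathfrak{j}$ for its Lie algebra and $\delta_J=\lvert\det\Ad\rvert$ for its modular character. The absolute value on $\C$ is the usual one. For a complex vector space $V$, we write $\C[V]$ for the algebra of polynomial functions, $\C[V]_+$ for the ideal of those vanishing at $0$, and $S^k(V)$ for the $k$-th symmetric power.

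\section{Preliminaries}\label{P:prelim}

\subsection{Groups}\label{S:groups}

Let $G$ be a complex connected reductive group and $B=TN$ a Borel subgroup with maximal torus $T$. Let $X^*$ and $X_*$ be the character and cocharacter lattices of $T$. We write $\Phi\supset\Phi^+$ for the roots and the positive roots, $W$ for the Weyl group, and $\rho$, $\rho^\vee$ for the half sums of the positive roots and coroots. Set $\fa=X_*\otimes\R$, and define $\exp:\fa\to T$ by $\beta\otimes r\mapsto\beta(e^r)$.

A continuous character $\chi$ of $T$ is given by a pair $(\mu,\nu)\in X^*\times\fa^*_\C$ through
$$\chi(\beta(z))=(z/\lvert z\rvert)^{\langle\mu,\beta\rangle}\lvert z\rvert^{\langle\nu,\beta\rangle},\qquad \beta\in X_*,\ z\in\C^\times .$$
We write $\chi=(\mu,\nu)$, and $\chi_\lambda=(\mu,\nu+\lambda)$ for $\lambda\in\fa^*_\C$.

We call $\chi$ {\em standard} if $\Re(\nu)$ is dominant. We call it {\em well ordered} if $\Re(\nu)+\epsilon\mu+\epsilon^2\Im(\nu)$ is dominant for all small $\epsilon>0$. Every $W$-orbit contains a well ordered character, and such a character is standard.

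Let $\chi$ be well ordered. Then $\Phi_L=\{\alpha\in\Phi\mid\chi\circ\alpha^\vee=1\}$ is the root system of the Levi factor $L\supset T$ of a parabolic subgroup $P\supset B$. The stabilizer of $\chi$ in $W$ is the Weyl group $W_L$ of $L$, and $\chi$ extends to a character $\chi_L$ of $L$. We set $\Phi_L^+=\Phi_L\cap\Phi^+$.

\subsection{Representations}\label{S:reps}

Let $I(\chi)=I_B(\chi)$ be the space of smooth functions on $G$ with $f(bg)=\chi(b)\delta_B(b)^{1/2}f(g)$ for $b\in B$. We use the following classical facts (\cite{Du}, \cite[Theorem 6.2]{Vo}).
\begin{itemize}
\item $I(\chi)$ is irreducible if $\chi$ is unitary.
\item The standard modules are the $I(\chi)$ with $\chi$ standard. Up to isomorphism they depend only on $W\chi$, so we may always take $\chi$ well ordered.
\item Every irreducible representation of $G$ is the unique irreducible quotient of a standard module. If it is generic, it equals this standard module.
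\end{itemize}

Restriction to a maximal compact subgroup identifies the spaces of all the $I(\chi_\lambda)$. This gives a meaning to meromorphic families of operators and of linear forms.

Let $B'\supset T$ be another Borel subgroup. The normalized intertwining operator $I_B(\chi)\to I_{B'}(\chi)$ is a product of rank one operators, each attached to a root $\alpha$. For fixed $\mu$, the operator attached to $\alpha$ is a meromorphic function of $\langle\nu,\alpha^\vee\rangle$. It is holomorphic and invertible outside a discrete set which does not meet $i\R$ (\cite{KS}, \cite[Chapter 10]{Wa}).

\subsection{Real forms and their orbits}\label{S:forms}

Let $\sigma$ be the complex conjugation of a real form of $G$. Set $H=G^\sigma$, and let $\eta$ be a character of $H/H^0$. For $g\in G$ set
$$\sigma_g=\Ad(g)\sigma\Ad(g)^{-1},\qquad H_g=gHg^{-1},\qquad \eta_g=\eta\circ\Ad(g)^{-1}.$$
Let $\cV=\{g\in G\mid\sigma_g(T)=T\}$. Every Borel subgroup contains a $\sigma$-stable maximal torus, which is unique up to conjugation by the real points of that Borel subgroup. Hence the natural map
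\begin{equation}\label{E:orbits}
T\backslash\cV/H\longrightarrow B\backslash G/H
\end{equation}
is a bijection, and these sets are finite \cite{Wo}. Note that the left-hand side does not depend on $B$.

For $g\in\cV$, define an involution $\vt=\vt_g$ of $X_*$ by $\sigma_g(\beta(z))=(\vt\beta)(\overline z)$. It also acts on $X^*$, and it permutes the roots. All the $\vt_g$ lie in one coset $W\vt_0$, where $\vt_0$ preserves $\Phi^+$ and depends only on the inner class of $\sigma$.

The involution $\vt$ determines a real form $T_\vt$ of $T$, and $T_\vt(\R)=T\cap H_g$. The identity component of $T_\vt(\R)$ consists of the elements $t\sigma_g(t)$, $t\in T$. Its group of components is generated by the $\beta(-1)$ with $\beta\in X_*^\vt$. In particular,
\begin{equation}\label{E:selfdual}
\chi=(\mu,\nu)\text{ is trivial on }T_\vt(\R)^0\iff \vt\mu=\mu\text{ and }\vt\nu=-\nu .
\end{equation}
We set $\Phi(\vt)=\Phi^+\cap\vt\Phi^+$.

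\begin{lem}\label{L:orbit}
Let $g\in\cV$ and $\vt=\vt_g$.
\begin{enumerate}[(i)]
\item Let $Q=MU\supset B$ be a parabolic subgroup whose Levi factor $M\supset T$ is $\sigma_g$-stable, for instance $Q=B$. Then $Q\cap H_g=(M\cap H_g)(U\cap H_g)$, and $\delta_{Q\cap H_g}=\delta_Q^{1/2}$ on this group.
\item The weights of $T_\vt(\R)$ on the complexified dual of $\fg/(\fb+\fh_g)$ are the roots in $\Phi(\vt)$. In particular $BgH$ has real codimension $\lvert\Phi(\vt)\rvert$, and it is open if and only if $\vt\Phi^+=-\Phi^+$.
\end{enumerate}
\end{lem}

\begin{pf}
(i) We have $Q\cap\sigma_g(Q)=M\ltimes(U\cap\sigma_g(U))$, and the first claim follows by taking real points. It suffices to compare the two positive characters at $t\in T_\vt(\R)$. There, $\delta_Q^{1/2}\delta_{Q\cap H_g}^{-1}(t)$ is the product of the $\lvert\alpha(t)\rvert$ over the roots $\alpha$ of $U$ with $\vt\alpha<0$. This set of roots is stable under $-\vt$, and $\lvert(-\vt\alpha)(t)\rvert=\lvert\alpha(t)\rvert^{-1}$. So the product is $1$.

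(ii) The real subspace $\fb+\fh_g$ contains $\sigma_g(\fb)$. So $\fg/(\fb+\fh_g)$ is the quotient of $\fg/(\fb+\sigma_g(\fb))$ by its real points. Its complexification is therefore $\fg/(\fb+\sigma_g(\fb))$, whose weights are the $-\alpha$ with $\alpha\in\Phi(\vt)$.
\end{pf}

\subsection{Bruhat's inequality}\label{S:bruhat}

Let $J$ be a real algebraic group. Let $p:Y\to Y'$ be a $J$-equivariant fibration of compact real algebraic manifolds, and assume that $J$ has finitely many orbits on $Y'$. Let $\mathcal{E}$ be an equivariant vector bundle on $Y$ and $E$ a representation of $J$. For $y\in Y'$, let $J_y$ be the stabilizer of $y$ and $\cN_y^*$ the complexified conormal space of its orbit. Set
$$d(y,k)=\dim\Hom_{J_y}\big(C^\infty(p^{-1}(y),\mathcal{E})\widehat\otimes E\otimes S^k(\cN_y^*)\otimes\delta_J\delta_{J_y}^{-1},\C\big).$$

\begin{lem}\label{L:bruhat}
The dimension of $\Hom_J(C^\infty(Y,\mathcal{E})\widehat\otimes E,\C)$ is at most $\sum_y\sum_{k\geqslant0}d(y,k)$, where $y$ runs over representatives of the orbits. For the subspace of forms which vanish on the sections supported above the open orbits, the same bound holds with $y$ running over the non-open orbits only.
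\end{lem}

This is Bruhat's method \cite{Br}; see \cite{KV} and \cite{CS} for vector-valued sections. One orders the orbits so that each initial union is open. A nonzero form has finite order, so it has a leading transverse symbol above the first orbit meeting its support. Frobenius descent places this symbol in one of the spaces above.

\subsection{Families of invariant forms}\label{S:families}

Suppose that $1\in\cV$, that $\vt=\vt_1$ acts by $-1$ on $\Phi$, and that $\chi=\eta$ on $T_\vt(\R)$. Let $\lambda_0\in\fa^*$ be strictly dominant with $\vt\lambda_0=-\lambda_0$. Then the integral over the open orbit
\begin{equation}\label{E:open}
f\in I(\chi_{z\lambda_0})\longmapsto\int_{T_\vt(\R)\backslash H}f(h)\eta(h)^{-1}dh
\end{equation}
converges absolutely for $\Re(z)$ large. It extends to a meromorphic family of $(H,\eta)$-equivariant continuous linear forms on $I(\chi_{z\lambda_0})$, $z\in\C$. This is the theorem of \'Olafsson \cite{Ol} and van den Ban \cite[\S 5]{vdB}, applied to the finitely many $H^0$-orbits which make up the given orbit.

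We now drop these assumptions on $\vt$, $\chi$ and $\lambda_0$.

\begin{lem}\label{L:limit}
Let $\Lambda_1(z),\dots,\Lambda_m(z)$, $z\in\C$, be meromorphic families of $(H,\eta)$-equivariant forms on $I(\chi_{z\lambda_0})$. If they are linearly independent at some point where they are holomorphic, then $\dim\Hom_H(I(\chi),\eta)\geqslant m$.
\end{lem}

\begin{pf}
Multiplying by powers of $z$, we may assume that the $\Lambda_i$ are holomorphic at $0$. Choose vectors $f_1,\dots,f_m$ such that $D(z)=\det(\Lambda_i(z)(f_j))$ is not identically zero. Suppose that $\sum c_i\Lambda_i(0)=0$ with, say, $c_1\neq0$. Replace $\Lambda_1$ by $z^{-1}\sum c_i\Lambda_i$, which is again holomorphic at $0$. This lowers the order of vanishing of $D$ at $0$ by one. After finitely many steps the $\Lambda_i(0)$ are independent, and they are equivariant by continuity.
\end{pf}

\subsection{Invariant theory of an involution}\label{S:invariants}

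Let $\theta$ be a holomorphic automorphism of $G$ with $\theta^2=1$. By \cite[Theorem 7.5]{St} there is a $\theta$-stable Borel pair, and in this section we take it to be $(B,T)$. Let $W^\theta$ be the centralizer of $\theta$ in $W$, and let $W_\theta\subset W^\theta$ be the image of the normalizer $N_{G^\theta}(T)$.

Let $R$ be the quotient of $\C[\fg^\theta]$ by the ideal generated by the restrictions of the elements of $\C[\fg]^G_+$. For a character $\eta$ of $G^\theta/(G^\theta)^0$, let $R^\eta$ be the $\eta$-isotypic subspace of $R$.

\begin{prop}\label{P:inv}
The dimension of $R^\eta$ is $[W^\theta:W_\theta]$ if $\eta$ is trivial on $T^\theta$, and $0$ otherwise. Moreover, $[W^\theta:W_\theta]$ is the number of $G^\theta$-orbits of $\theta$-stable Borel pairs.
\end{prop}

\begin{pf}
The space $\ft^\theta$ contains the regular element $\rho^\vee$. So its centralizer in $G$ is $T$, it is a Cartan subalgebra of $\fg^\theta$, and $W^\theta$ acts faithfully on it. The same holds for any $\theta$-stable Borel pair, so the tori of all such pairs are $G^\theta$-conjugate. The $\theta$-stable Borel subgroups containing $T$ form a torsor under $W^\theta$. This gives the last claim.

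Next we show that $\C[\ft]^W\to\C[\ft^\theta]^{W^\theta}$ is onto; this is a case of Springer's theory of regular elements \cite{Sp}. Choose homogeneous basic invariants $f_1,\dots,f_n$ of $W$ such that $\theta f_i=f_i$ for $i\leqslant r$ and $\theta f_i=-f_i$ for $i>r$. The map $(f_1,\dots,f_n)$ is $\theta$-equivariant and \'etale at $\rho^\vee$, so $r=\dim\ft^\theta$. The $f_i$ with $i>r$ vanish on $\ft^\theta$. Hence $(f_1,\dots,f_r)$ defines a finite map $\ft^\theta/W^\theta\to\C^r$. Two regular elements of $\ft^\theta$ with the same image are conjugate under a unique element of $W$, and this element must commute with $\theta$. So the map is birational, and it is an isomorphism because $\C^r$ is normal.

In particular $\C[\ft^\theta]^{W^\theta}$ is a polynomial algebra. By the Chevalley-Shephard-Todd theorem, the coinvariant algebra $C$ of $W^\theta$ acting on $\ft^\theta$ is the regular representation of $W^\theta$.

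Finally, $G^\theta=(G^\theta)^0N_{G^\theta}(T)$. By Chevalley's restriction theorem for $(G^\theta)^0$, the $\eta$-isotypic subspace of $\C[\fg^\theta]$ is identified with the $\eta$-isotypic subspace of $\C[\ft^\theta]$ for $N_{G^\theta}(T)$. Taking isotypic subspaces is exact, so $R^\eta$ is the $\eta$-isotypic subspace of $C$. Since $T^\theta$ acts trivially on $C$, this subspace is zero unless $\eta$ is trivial on $T^\theta$. In that case $\eta$ is a character of $W_\theta$, and it occurs $[W^\theta:W_\theta]$ times in the regular representation of $W^\theta$.
\end{pf}

\section{Galois periods and proof of the main theorems}\label{P:main}

\subsection{The multiplicity formula}\label{S:statement}

Let $\sigma$, $H$ and $\eta$ be as in Section \ref{S:forms}, and let $\chi=(\mu,\nu)$ be well ordered. We say that the double coset $BgH$, with $g\in\cV$, is {\em adapted} if
\begin{enumerate}[({A}1)]
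\item $\chi=\eta_g$ on $T_{\vt_g}(\R)$;
\item $\vt_g\Phi_L^+=-\Phi_L^+$.
\end{enumerate}

\begin{theo}\label{T:main}
The dimension of $\Hom_H(I(\chi),\eta)$ is the number of adapted double cosets.
\end{theo}

All adapted double cosets have the same involution, by \eqref{E:selfdual} and the next lemma.

\begin{lem}\label{L:unique}
At most one $\vt\in W\vt_0$ satisfies $\vt\mu=\mu$, $\vt\nu=-\nu$ and $\vt\Phi_L^+=-\Phi_L^+$. If it exists, it is an involution, and we denote it by $\vt_\chi$.
\end{lem}

\begin{pf}
The quotient of two such elements lies in $W$, fixes $\chi$ and preserves $\Phi_L^+$. The same is true of the square of one of them. An element of $W_L$ which preserves $\Phi_L^+$ is trivial.
\end{pf}

Here are two examples. Let $I=\chi_1\times\dots\times\chi_n$ be a standard module of $\GL_n(\C)$, let $\eta=1$, and set $\xi^c(z)=\xi(\overline z)$.
\begin{itemize}
\item For $H=U(p,q)$, the orbits correspond to involutions $w$ of $\{1,\dots,n\}$ with a sign on each fixed point, subject to the signature being $(p,q)$. We have $\vt=-w$. The multiplicity is zero unless the multiset of the $\chi_i$ is stable under $\xi\mapsto\xi^c$. In that case, let $2r$ be the number of $i$ with $\chi_i\neq\chi_i^c$. The multiplicity is then $\binom{n-2r}{p-r}$.
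\item For $H=\GL_n(\R)$, there is one orbit for each involution $w$, and $\vt=w$. The multiplicity is $1$ if the multiset of the $\chi_i$ is stable under $\xi\mapsto(\xi^c)^{-1}$ and each $(z/\lvert z\rvert)^k$ with $k$ odd occurs an even number of times. It is $0$ otherwise. For generic representations this is the classification of \cite{PWZ}.
\end{itemize}

We now recall Prasad's character. The weight $\rho$ restricts to a quadratic character of the center of $G_{sc}$, the simply connected cover of the derived group. For $h\in H$, choose $\widetilde h\in G_{sc}$ with the same image as $h$ in the adjoint group, and set $\omega(h)=\rho(\widetilde h^{-1}\sigma(\widetilde h))$. This defines a character of $H/H^0$.

The definition is compatible with conjugation. For $\beta\in X_*^{\vt_g}$, we may lift $\beta(-1)$ to the exponential of $i\pi\beta$ in $G_{sc}$, which gives $\omega_g(\beta(-1))=(-1)^{\langle2\rho,\beta\rangle}$. Consider the following condition on $\chi$:
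\begin{equation}\label{E:star}
\vt_\chi\text{ exists, and }\chi(\beta(-1))=(-1)^{\langle2\rho,\beta\rangle}\text{ for all }\beta\in X_*^{\vt_\chi}.
\end{equation}
For $\eta=\omega$, a double coset $BgH$ is adapted if and only if \eqref{E:star} holds and $\vt_g=\vt_\chi$.

\subsection{A positivity lemma}\label{S:positivity}

\begin{lem}\label{L:pos}
Let $\chi$ be standard, $g\in\cV$ and $\vt=\vt_g$. Set $a=\exp(\rho^\vee+\vt\rho^\vee)\in T_\vt(\R)$.
\begin{enumerate}[(i)]
\item We have $\lvert\chi(a)\rvert\geqslant1$, and $\alpha(a)>1$ for every $\alpha\in\Phi(\vt)$.
\item Suppose that $\chi\alpha_1\cdots\alpha_k=\eta_g$ on $T_\vt(\R)$, where $\alpha_1,\dots,\alpha_k\in\Phi(\vt)$. Then $k=0$.
\end{enumerate}
\end{lem}

\begin{pf}
The vector $-\vt\rho^\vee$ is the half sum of some positive system of coroots, so it equals $w\rho^\vee$ for some $w\in W$. Thus $\rho^\vee+\vt\rho^\vee$ is a sum of positive coroots, and its pairing with $\Re(\nu)$ is nonnegative. Its pairing with $\alpha\in\Phi(\vt)$ is the sum of the heights of the positive roots $\alpha$ and $\vt\alpha$. This proves (i). For (ii), take absolute values at $a$.
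\end{pf}

\subsection{The trivial character}\label{S:trivial}

\begin{prop}\label{P:trivial}
The dimension of $\Hom_H(I(1),\eta)$ is at most the number of open $H$-orbits on $B\backslash G$ such that $\eta$ is trivial on the stabilizers of their points.
\end{prop}

\begin{pf}
Choose a maximal compact subgroup $K$ of $G$ whose conjugation $c$ commutes with $\sigma$. Then $\theta=c\sigma$ is a holomorphic involution, and $K_H=K\cap H$ is a maximal compact subgroup of both $H$ and $G^\theta$. So we may regard $\eta$ as a character of the component group of $G^\theta$. Let $\fs=i\fk$, and let $\fs=\fs^+\oplus\fs^-$ be its decomposition under $\theta$. Then $\fg=\fk\oplus\fs$ and $\fh=\fk_H\oplus\fs^-$.

Let $V$ be the Harish-Chandra module of $I(1)$. It is irreducible, and $V^K$ is a line $\C v_0$. Let $V_n$ be the span of the vectors obtained from $v_0$ by applying at most $n$ elements of $\fg$. The $V_n$ form an exhaustive $K$-stable filtration of $V$. The algebra $\fk$ acts by zero on $\gr V$, so $\gr V$ is a $K$-equivariant quotient of the symmetric algebra $S(\fs_\C)$.

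Let $f\in S(\fs_\C)^K$ be homogeneous of positive degree. Its symmetrization maps $v_0$ into $V^K=V_0$. Hence $f$ annihilates $\gr V$.

Give $V/\fh V$ the quotient filtration. Since $\fs^-\subset\fh$, its associated graded is a $K_H$-equivariant quotient of
$$S(\fs_\C)\big/\big(\fs^-,\,S(\fs_\C)^K_+\big).$$
A nondegenerate form invariant under $K$ and $\theta$ identifies $S(\fs_\C)$ with $\C[\fg]$. It identifies the algebra above with the algebra $R$ of Section \ref{S:invariants}. An element of $\Hom_H(I(1),\eta)$ is determined by its restriction to $V$, and this restriction factors through the $\eta$-isotypic part of $V/\fh V$. Therefore
$$\dim\Hom_H(I(1),\eta)\leqslant\dim R^\eta .$$

The statement to be proved does not depend on the Borel pair. So we may take $(B,T)$ to be $\theta$-stable, with $\ft^\theta$ the complexification of a Cartan subalgebra of $\fk_H$. Then $T$ is stable under $c$ and $\sigma$, and $\vt_1=-\theta$. By Proposition \ref{P:inv} we may assume that $\eta$ is trivial on $T^\theta$, and hence on $T\cap H$. It remains to exhibit $[W^\theta:W_\theta]$ open orbits with stabilizer $T\cap H$.

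Each of the $\lvert W^\theta\rvert$ $\theta$-stable Borel subgroups $B'\supset T$ is opposite to $\sigma(B')$. So its $H$-orbit is open, with stabilizer $T\cap H$. If $h\in H$ conjugates one of these Borel subgroups to another, then $h$ normalizes $T=B'\cap\sigma(B')$. By the Cartan decomposition of the $c$-stable group $N_H(T)$, the image of $h$ in $W$ comes from $N_{K_H}(T)$. It therefore lies in $W_\theta$, and we obtain at least $[W^\theta:W_\theta]$ orbits.
\end{pf}

\subsection{The upper bound}\label{S:upper}

We now show that $\dim\Hom_H(I(\chi),\eta)$ is at most the number of adapted double cosets. Let $P=LU$ be the parabolic subgroup attached to $\chi$ in Section \ref{S:groups}, and let $I^L(1)$ be the principal series of $L$ induced from the trivial character.

Apply Lemma \ref{L:bruhat} to the action of $H$ on the fibration $B\backslash G\to P\backslash G$. It gives
\begin{equation}\label{E:upper}
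\dim\Hom_H(I(\chi),\eta)\leqslant\sum_{g\in P\backslash G/H}\ \sum_{k\geqslant0}d(g,k),
\end{equation}
where, with $\cN_g=\fg/(\fp+\fh_g)$,
$$d(g,k)=\dim\Hom_{P\cap H_g}\big(I^L(1)\otimes\chi_L\delta_P^{1/2}\delta_{P\cap H_g}^{-1}\otimes S^k(\cN_g^*),\eta_g\big).$$

Suppose that $d(g,k)\neq0$. The orbits of $P\cap H_g$ on $B\backslash P$ correspond to the double cosets $BpgH$, $p\in P$, so they are finite in number. Apply Lemma \ref{L:bruhat} again, to this action with $Y=Y'=B\backslash P$. One of the orbits must contribute. After changing $g$ within $PgH$, we may assume that it is the orbit of the base point and that $g\in\cV$. By Lemma \ref{L:orbit}(i) the modular characters cancel, and for some $j\geqslant0$ we get
$$\Hom_{B\cap H_g}\big(\chi\otimes S^k(\cN_g^*)\otimes S^j(\cN'^*),\eta_g\big)\neq0,\qquad \cN'=\fp/(\fb+\fp\cap\fh_g).$$
There is an exact sequence
$$0\to\cN'\to\fg/(\fb+\fh_g)\to\cN_g\to0.$$
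By Lemma \ref{L:orbit}(ii), the weights of $\cN_g^*$ and of $\cN'^*$ therefore lie in $\Phi(\vt_g)$. Lemma \ref{L:pos}(ii) now gives $j=k=0$, and $\chi=\eta_g$ on $T_{\vt_g}(\R)$.

By \eqref{E:selfdual}, $\vt_g$ preserves $\Phi_L$, so $L$ is $\sigma_g$-stable. Lemma \ref{L:orbit}(i) then yields
$$d(g,0)\leqslant\dim\Hom_{L\cap H_g}(I^L(1),\eta'),\qquad \eta'=\eta_g\chi_L^{-1}.$$
The character $\eta'$ of $L\cap H_g$ is trivial on the Cartan subgroup $T_{\vt_g}(\R)$, and hence on the identity component. So Proposition \ref{P:trivial} applies to $L$. It bounds $d(g,0)$ by the number of open orbits of $L\cap H_g$ on $(B\cap L)\backslash L$ on whose stabilizers $\eta'$ is trivial.

Since $U\cap H_g$ acts trivially on $B\backslash P$, the map $l\mapsto BlgH$ is a bijection from $(B\cap L)\backslash L/(L\cap H_g)$ onto the set of double cosets contained in $PgH$. Choose the representative $l$ so that $lg\in\cV$. By Lemma \ref{L:orbit}(ii) applied to $L$, the orbit of $l$ is open exactly when $lg$ satisfies (A2). In that case $\eta'$ is trivial on its stabilizer exactly when $lg$ satisfies (A1). Thus $d(g,0)$ is at most the number of adapted double cosets in $PgH$. Together with \eqref{E:upper}, this proves the upper bound.

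\subsection{The lower bound}\label{S:lower}

Let $g_1,\dots,g_m\in\cV$ represent the adapted double cosets, and assume that $m\geqslant1$. They all have the same involution $\vt=\vt_\chi$. Choose $\lambda_0,\lambda_1\in\fa^*$ with $\vt\lambda_0=-\lambda_0$ and $\vt\lambda_1=\lambda_1$, in general position, so that
$$\langle\lambda_0,\alpha^\vee\rangle=0\iff\vt\alpha=\alpha,\qquad\langle\lambda_1,\alpha^\vee\rangle=0\iff\vt\alpha=-\alpha .$$
Let $Q=MU'$ be the parabolic subgroup whose roots are the $\alpha$ with $\langle\lambda_1,\alpha^\vee\rangle\geqslant0$. It is stable under every $\sigma_{g_i}$, and $\vt$ acts by $-1$ on the roots of $M$. Let $B'\subset Q$ be the Borel subgroup containing $T$ such that $\lambda_0$ is strictly dominant for $B'\cap M$.

For $g\in\{g_1,\dots,g_m\}$ and $f\in I_{B'}(\chi_{z\lambda_0})$, set
$$\Lambda_g(z)(f)=\int_{(Q\cap H_g)\backslash H_g}\ \int_{T_\vt(\R)\backslash M\cap H_g}f(m'hg)\,\delta_Q(m')^{-1/2}\,\eta_g(m'h)^{-1}\,dm'\,dh .$$
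By (A1), the inner integral is the integral \eqref{E:open} for the group $M$. As a function of $h$, it transforms under $Q\cap H_g$ by $\delta_Q^{1/2}=\delta_{Q\cap H_g}$. The outer integral is therefore well defined. It is taken over a compact space, because $Q$ is $\sigma_g$-stable. Hence $\Lambda_g(z)$ converges absolutely for $\Re(z)$ large, and it extends to a meromorphic family of $(H,\eta)$-equivariant forms.

For $\Re(z)$ large, $\Lambda_g(z)$ is given by a nowhere vanishing density on the orbit $B'gH$. The orbits $B'g_iH$ are distinct by \eqref{E:orbits}, and they have the same dimension by Lemma \ref{L:orbit}(ii). So none of them meets the closure of another. It follows that the $\Lambda_{g_i}(z)$ are linearly independent for $\Re(z)$ large.

Let $A(z):I_B(\chi_{z\lambda_0})\to I_{B'}(\chi_{z\lambda_0})$ be the normalized intertwining operator. If $\vt\alpha\neq\alpha$, then $\langle\nu+z\lambda_0,\alpha^\vee\rangle$ is a nonconstant function of $z$. If $\vt\alpha=\alpha$, it is identically zero, since $\vt\nu=-\nu$. By Section \ref{S:reps}, $A(z)$ is thus meromorphic, and invertible outside a discrete set. Lemma \ref{L:limit}, applied to the families $\Lambda_{g_i}(z)\circ A(z)$, gives $\dim\Hom_H(I(\chi),\eta)\geqslant m$. This completes the proof of Theorem \ref{T:main}. $\blacksquare$

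\subsection{The fibers of base change}\label{S:fibers}

Fix a pinning of $\widehat G$, with Borel pair $(\widehat B,\widehat T)$, so that $X_*$ is the character lattice of $\widehat T$. Let $w_0$ be the longest element of $W$. The $L$-group of $\bG^{op}$ is $\widehat G\rtimes\{1,\iota\}$, where the nontrivial Galois element $\iota$ acts by the pinned automorphism inducing $-w_0\vt_0$ on $X_*$.

Let $\chi$ be well ordered. The parameter $\phi:\C^\times\to\widehat T$ of $I(\chi)$ is defined by $\beta(\phi(z))=\chi(\beta(z))$ for $\beta\in X_*$. The Zariski closure of its image is a torus. So $S_\phi$ is connected, and it is the Levi subgroup $\widehat L$ dual to $L$.

\begin{prop}\label{P:fibers}
The sum of $\deg(\widetilde\phi)$ over the lifts of $\phi$ equals $\lvert H^1(\R,T_{\vt_\chi})\rvert$ if \eqref{E:star} holds. If \eqref{E:star} fails, then $\phi$ has no lift.
\end{prop}

\begin{pf}
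Write $W_\R=\C^\times\cup j\C^\times$ with $j^2=-1$. A lift is determined by $y=\widetilde\phi(j)\in\widehat G\iota$, subject to
\begin{equation}\label{E:lift}
y\phi(z)y^{-1}=\phi(\overline z)\quad(z\in\C^\times),\qquad y^2=\phi(-1).
\end{equation}
Such a $y$ acts on $\widehat L$ by an automorphism of square $1$, and $S_{\widetilde\phi}=\widehat L^y$. Apply Proposition \ref{P:inv} to $\widehat L$ with the trivial character. It shows that $\deg(\widetilde\phi)$ is the number of $\widehat L^y$-orbits of $y$-stable Borel pairs of $\widehat L$, which is positive.

The sum of the degrees is therefore the number of $\widehat L$-orbits of pairs consisting of a solution $y$ of \eqref{E:lift} and a $y$-stable Borel pair. Equivalently, it is the number of $\widehat T$-conjugacy classes of solutions $y$ which normalize $(\widehat B\cap\widehat L,\widehat T)$.

Let $y\in\widehat G\iota$ normalize $\widehat T$, let $\theta$ be its action on $X_*$, and set $\vt=-\theta\in W\vt_0$. The first equation of \eqref{E:lift} says that $\vt\mu=\mu$ and $\vt\nu=-\nu$. Given this, $y$ normalizes $\widehat B\cap\widehat L$ if and only if $\vt\Phi_L^+=-\Phi_L^+$. So there is no solution unless $\vt_\chi$ exists. If it exists, we must solve $y^2=\phi(-1)$ among the elements which act by $\theta=-\vt_\chi$.

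Write $\theta=w\iota$, and let $n_w\in\widehat G$ be the Tits representative of $w$. These elements are the $y=tn_w\iota$ with $t\in\widehat T$. Since $\theta^2=1$ and $\iota$ preserves the pinning, \cite[Lemma 2.1.A]{LS} gives
$$(n_w\iota)^2=n_wn_{w^{-1}}=(\rho-w\rho)(-1)=(\rho+\vt_\chi\rho)(-1).$$
So the equation to solve is
$$t\theta(t)=\phi(-1)\cdot(\rho+\vt_\chi\rho)(-1).$$
The image of $t\mapsto t\theta(t)$ is the common kernel of the characters $\beta\in X_*$ with $\vt_\chi\beta=\beta$. Such a $\beta$ takes the value $\chi(\beta(-1))(-1)^{\langle2\rho,\beta\rangle}$ on the right-hand side. Hence there is a solution exactly when \eqref{E:star} holds.

In that case, the $\widehat T$-conjugacy classes of solutions form a torsor under the group
$$\{t\in\widehat T\mid t\theta(t)=1\}\big/\{u\theta(u)^{-1}\mid u\in\widehat T\}.$$
Decompose the lattice $(X_*,\vt_\chi)$ as a sum of trivial, sign and regular lattices. A sign summand contributes a factor $2$ to the order of this group, and also to the order of $H^1(\R,T_{\vt_\chi})$. The other summands contribute $1$ to both.
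\end{pf}

\subsection{Proof of Theorem \ref{T1}}\label{S:proof1}

Let $\sigma$ be the conjugation defined by the quasi-split group $\bG$. Choose $(B,T)$ to be $\sigma$-stable, so that $\vt_1=\vt_0$. The following fact is well known.

\begin{lem}\label{L:tori}
Every involution $\vt\in W\vt_0$ equals $\vt_g$ for some $g\in\cV$.
\end{lem}

\begin{pf}
We argue by induction on the number $\ell(\vt)$ of positive roots sent to negative roots. If $\ell(\vt)=0$, then $\vt=\vt_0$. Otherwise, choose a simple root $\alpha$ with $\vt\alpha<0$.

If $\vt\alpha\neq-\alpha$, then $\ell(s_\alpha\vt s_\alpha)=\ell(\vt)-2$. So $s_\alpha\vt s_\alpha=\vt_g$ for some $g$, and we multiply $g$ on the left by a representative of $s_\alpha$.

If $\vt\alpha=-\alpha$, then $s_\alpha\vt$ is an involution with $\ell(s_\alpha\vt)=\ell(\vt)-1$. So it equals some $\vt_g$, and it fixes $\alpha$. The rank one subgroup $G_\alpha$ is then $\sigma_g$-stable and split over $\R$, and hence contains a compact maximal torus. Choose $u\in G_\alpha$ such that $u^{-1}(T\cap G_\alpha)u$ is the complexification of this torus. Then $\vt_{ug}=s_\alpha\vt_g=\vt$.
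\end{pf}

Write $I=I(\chi)$ with $\chi$ well ordered. Suppose first that \eqref{E:star} fails. Then $\phi$ has no lift, by Proposition \ref{P:fibers}. Moreover $\Hom_H(I,\omega)=0$ for every inner form $H$, by Theorem \ref{T:main}. This proves (i) and (ii) in this case. It also proves (iii): an irreducible representation is a quotient of its standard module, and a lift exists as soon as \eqref{E:star} holds.

Suppose now that \eqref{E:star} holds, and set $\vt=\vt_\chi$. By Lemma \ref{L:tori}, the group $\bG(\R)$ has an adapted double coset. This gives (ii).

For (i), let $Z=\{x\in G\mid x\sigma(x)=1\}$. The group $G$ acts on $Z$ by $x\mapsto gx\sigma(g)^{-1}$. The orbits are indexed by $H^1(\R,\bG)$, and the stabilizer of $x$ is the group $H_x$ of fixed points of $\Ad(x)\sigma$. By Theorem \ref{T:main} and \eqref{E:orbits}, the left-hand side of (i) is the number of $T$-orbits on
$$Z_\vt=\{x\in Z\mid\Ad(x)\sigma\text{ preserves }T\text{ and induces }\vt\}.$$
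By Lemma \ref{L:tori}, this set contains an element $x_0$. Let $\sigma'=\Ad(x_0)\sigma$. Then $Z_\vt$ consists of the $tx_0$ with $t\in T$ and $t\sigma'(t)=1$, and $u\in T$ acts by $t\mapsto ut\sigma'(u)^{-1}$. So the number of orbits is $\lvert H^1(\R,T_\vt)\rvert$. By Proposition \ref{P:fibers}, this is also the right-hand side of (i). $\blacksquare$

\subsection{Proof of Theorem \ref{T2}}\label{S:proof2}

Let $G=\GL_n(\C)$ with its usual Borel pair, let $H=U(V)$, and let $\chi=(\mu,\nu)=\chi_1\otimes\dots\otimes\chi_n$ be standard. We use three standard properties of the Weil representation (see \cite{Ku}).
\begin{enumerate}[(W1)]
\item The restriction of $\Omega_{V'\oplus V''}$ to $U(V')\times U(V'')$ is $\Omega_{V'}\widehat\otimes\Omega_{V''}$.
\item The sum of the Weil representations of the two lines contains each character of $U(1)$ exactly once.
\item The Weil representation of a hyperbolic plane is realized on the Schwartz space $\mathcal{S}(\C)$. The element $\mathrm{diag}(t,\overline t^{-1})$ sends $\varphi$ to $x\mapsto\kappa(t)\lvert t\rvert\varphi(tx)$. The upper unipotent subgroup acts by multiplication by the functions $e^{ib\lvert x\rvert^2}$, $b\in\R$.
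\end{enumerate}

\noindent{\em The upper bound.} By Lemmas \ref{L:bruhat} and \ref{L:orbit}, the multiplicity is at most the sum, over the double cosets and over $k\geqslant0$, of the dimensions of the spaces
\begin{equation}\label{E:weil}
\Hom_{B\cap H_g}\big(\chi\otimes S^k(\cN^*)\otimes\overline{\Omega_V},\C\big),\qquad\cN=\fg/(\fb+\fh_g).
\end{equation}
Here $g\in\cV$, and $\vt_g=-w$ for an involution $w$ of $\{1,\dots,n\}$. For the form preserved by $H_g$, the basis vector $e_i$ pairs nontrivially with $e_{w(i)}$ and with no other basis vector.

Suppose that $w$ has $r\geqslant1$ transpositions and that \eqref{E:weil} is nonzero. Filter $S^k(\cN^*)$ by $B\cap H_g$-stable subspaces with one-dimensional quotients. We obtain a nonzero $N\cap H_g$-invariant form $\ell$ on $\overline{\Omega_V}$ which transforms under $T_{\vt_g}(\R)$ by $(\chi\alpha_1\cdots\alpha_k)^{-1}$, for some $\alpha_i\in\Phi(\vt_g)$. By Lemma \ref{L:pos}(i), the element $a$ of that lemma acts on $\ell$ by a scalar of modulus at most $1$.

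On the other hand, $V$ is the orthogonal sum of a space $V_0$ and of the $r$ hyperbolic planes spanned by $e_i$ and $e_{w(i)}$, for $i<w(i)$. The element $a$ acts trivially on $V_0$. It acts on these planes by $\mathrm{diag}(a_i,a_i^{-1})$, where $a_i=e^{w(i)-i}>1$. By (W1), we may view $\ell$ as a form on $\mathcal{S}(\C^r)\widehat\otimes\overline{\Omega_{V_0}}$.

The group $N\cap H_g$ contains the upper unipotent subgroup of each plane. So by (W3), $\ell$ is supported at $0\in\C^r$. It is therefore a finite sum of forms $\varphi\mapsto\ell_D((D\varphi)(0))$, where $D$ is a monomial in the partial derivatives. On such a form, $a$ acts by a scalar of modulus at least $\prod a_i>1$. This is a contradiction.

So only the orbits with $w=1$ contribute. They correspond to the sequences $(V'_1,\dots,V'_n)$ of isometry classes of lines with $V\simeq\bigoplus V'_i$, and their stabilizer is $U(1)^n$. By (W1) and (W2), such an orbit contributes $1$ if $V'_i\simeq V_i$ for all $i$, and $0$ otherwise. This is the required upper bound.

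\medskip
\noindent{\em The lower bound.} Let $V=V_1\oplus\dots\oplus V_n$ with $V_i=\C e_i$, so that $B\cap H=U(1)^n$. For $\lambda\in\fa^*$, let $f_\lambda\in I((0,\lambda))$ be the spherical vector with $f_\lambda(1)=1$. It is a positive function. We claim that
\begin{equation}\label{E:conv}
\int_Hf_\lambda(h)\,dh<\infty\quad\text{if $\lambda$ is strictly dominant.}
\end{equation}

Consider the family \eqref{E:open} on $I((0,\lambda+z\rho))$, and suppose that it has a pole at a real point $z_0\geqslant0$. Its leading coefficient is a nonzero $H$-invariant form. This form vanishes on the sections supported in the open orbits, because on these sections the integral is entire in $z$. By Lemmas \ref{L:bruhat}, \ref{L:orbit} and \ref{L:pos}(ii), the character $(0,\lambda+z_0\rho)$ is then trivial on $T_{\vt_g}(\R)$ for some non-open orbit. By \eqref{E:selfdual}, $\vt_g$ sends the strictly dominant weight $\lambda+z_0\rho$ to its negative. Hence $\vt_g\Phi^+=-\Phi^+$ and the orbit is open, a contradiction.

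Thus $z\mapsto\int_Hf_\lambda\,(f_\rho/f_0)^z\,dh$ converges for large $z$, and its continuation has no singularity on $[0,\infty[$. It is the Laplace transform of a positive measure. By Landau's theorem it converges at $z=0$, which proves \eqref{E:conv}.

Let $\varphi_0\in\Omega_V$ be a nonzero vector on which $U(1)^n$ acts by $\chi$. Set
$$\Lambda(f\otimes\overline\varphi)=\int_Hf(h)\,\overline{\langle\Omega_V(h)\varphi,\varphi_0\rangle}\,dh,\qquad f\in I(\chi),\ \varphi\in\Omega_V.$$
Let $\lVert h\rVert$ denote the operator norm. By the Cartan decomposition of $H$, (W1) and (W3), there is a continuous seminorm $q$ on $\Omega_V$ such that
$$\lvert\langle\Omega_V(h)\varphi,\varphi_0\rangle\rvert\leqslant q(\varphi)\lVert h\rVert^{-1}.$$
We also have $\lvert f\rvert\leqslant(\sup_K\lvert f\rvert)f_{\Re(\nu)}$, where $K=U(n)$.

On $H$, the function $f_0/f_\rho$ is bounded by a constant times a power of $\lVert h\rVert$. So for small $\epsilon>0$, the function $f_{\Re(\nu)}(h)\lVert h\rVert^{-1}$ is bounded by a constant times $f_{\Re(\nu)+\epsilon\rho}(h)$. By \eqref{E:conv}, the integral defining $\Lambda$ converges absolutely and gives a continuous $H$-invariant form.

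For $\varphi=\varphi_0$, the integrand is left $U(1)^n$-invariant. The integral is then nonzero for a suitable $f$ supported near the base point of the open orbit $U(1)^n\backslash H$. So $\Lambda\neq0$, which proves the formula of Theorem \ref{T2}. Its last assertion follows from Section \ref{S:reps}. $\blacksquare$

\end{document}
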